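\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\mR{\mathbb R}\def\mT{\mathbb T}\def\mZ{\mathbb Z}\def\mV{\mathbb V}
\def\mE{\mathbb E}\def\bE{\mathbf E}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cS{\mathcal S}
\def\cB{\mathcal B}\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cH{\mathcal H}
\def\sD{\mathsf D}\def\sJ{\mathsf J}\def\fH{\mathfrak H}\def\fd{\mathfrak d}
\def\dif{\mathrm d}\def\e{\mathrm e}\def\eps{\varepsilon}
\def\la{\lambda}\def\La{\Lambda}\def\om{\omega}\def\nn{\nabla}\def\p{\partial}
\def\<{\langle}\def\>{\rangle}
\def\tr{\operatorname{tr}}\def\im{\operatorname{Im}}\def\diam{\operatorname{diam}}
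\allowdisplaybreaks

\begin{document}

\title[The hyperbolic sine-Gordon model for $\beta^2<6\pi$]
{The hyperbolic sine-Gordon model as a kinetic SDE:\\ invariant Gibbs dynamics for $\beta^2<6\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Gibbs dynamics of the renormalized stochastic damped wave equation
$$\p_t^2u+\p_tu+(1-\Delta)u+\gamma\sin(\beta u)=\sqrt2\,\dot W\quad\text{on }\mT^2$$
for all $\beta^2<6\pi$, that is, up to the critical threshold identified by Zine. The full sequence of truncated dynamics converges in law. The limit is a Markov process which does not depend on the cutoff, preserves the sine-Gordon measure, and is a weak solution of the Wick renormalized equation. The dynamics was known, in the stronger pathwise sense, for $\beta^2$ below about $2.046\pi$. We treat the equation as an infinite-dimensional kinetic SDE whose distributional drift is divergence free in the velocity, and we estimate its Kolmogorov equation uniformly in the cutoff.
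\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>0$, $\gamma\in\mR$ and $\La:=1-\Delta$ on $\mT^2=(\mR/2\pi\mZ)^2$. The hyperbolic sine-Gordon model is the second-order equation
\begin{align}\label{SG}
\p_t^2u+\p_tu+\La u+\gamma\sin(\beta u)=\sqrt2\,\dot W,
\end{align}
where $W$ is a cylindrical Wiener process on $L^2(\mT^2)$. With $v=\p_tu$ it becomes the kinetic system
\begin{align}\label{kin}
\dif u_t=v_t\dif t,\qquad \dif v_t=-\big(v_t+\La u_t+\gamma\sin(\beta u_t)\big)\dif t+\sqrt2\,\dif W_t.
\end{align}
The field $u_t$ is only a distribution, so the sine has to be renormalized. For a smooth real function $a$, and a real, even, rapidly decreasing Fourier multiplier $m$, define the Wick exponentials
\begin{align*}
\Theta(a):=\exp\Big(i\beta\<u,a\>+\frac{\beta^2}2\<a,\La^{-1}a\>\Big),\qquad \Theta[m](x):=\Theta(m\delta_x).
\end{align*}
They are functions of $u$. As in \cite[Definition 1.1]{CHZ}, we give a meaning to the time integral of the drift rather than to the drift itself.

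\begin{definition}[Weak solutions]\label{def:weak}
A weak solution of \eqref{kin} consists of a filtered probability space, a cylindrical Wiener process $W$ for that filtration, and a continuous adapted distribution-valued process $(u,v,A)$ such that
\begin{align}\label{weak}
u_t=u_0+\int_0^tv_r\dif r,\qquad v_t=v_0-\int_0^t(v_r+\La u_r)\dif r-A_t+\sqrt2\,W_t,
\end{align}
and, for every $t\geq0$ and every real trigonometric polynomial $\varphi$,
\begin{align}\label{drift}
\<A_t,\varphi\>=\lim_{\eps\downarrow0}\gamma\int_0^t\big\<\im\Theta[\e^{-\eps\La}](u_r),\varphi\big\>\dif r\quad\text{in }L^2(\Omega).
\end{align}
\end{definition}

\subsection{Main results}

Let $\Pi\in C_c^\infty(\mR^2;[0,1])$ be even, supported in the unit ball and equal to $1$ near the origin. Let $\Pi_N$ be the multiplier with symbol $\Pi(\xi/N)$. The truncated equation of \cite{ORSW,Zine} is
\begin{align}\label{trunc}
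\dif u^N_t=v^N_t\dif t,\qquad
\dif v^N_t=-\big(v^N_t+\La u^N_t+\gamma\Pi_N\im\Theta[\Pi_N](u^N_t)\big)\dif t+\sqrt2\,\dif W_t .
\end{align}
Let $\nu$ be the centered Gaussian law of $(u,v)$ with covariance $\La^{-1}\oplus\mathrm{Id}$. We start \eqref{trunc} from its invariant measure
$$\dif\rho^N\propto\exp\Big(\frac\gamma\beta\int_{\mT^2}\operatorname{Re}\Theta[\Pi_N]\dif x\Big)\dif\nu .$$
A \emph{cylinder function} is a $C_c^\infty$ function of finitely many real Fourier coefficients of $(u,v)$. Our first result concerns the transition semigroup $P^N_t$ of \eqref{trunc}.

\begin{theorem}\label{main1}
Let $\beta^2<6\pi$ and $\sD_N:=N^{-1/2}\big((N-\Delta)^{1/4}\nn_v,\,(N-\Delta)^{-1/4}\nn_u\big)$, where $\nn_u,\nn_v$ are the $L^2(\mT^2)$-gradients. For every cylinder function $f$ and every $k\geq1$,
$$\limsup_{N\to\infty}\ \sup_{t\in[0,1]}\int|\sD_N^kP^N_tf|_{\rm HS}^2\,\dif\rho^N<\infty .$$
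\end{theorem}

This is a special case of Theorem \ref{pde}, which is the main tool for the next result.

\begin{theorem}\label{main2}
Let $0<\beta^2<6\pi$, $\gamma\in\mR$ and $\eps\in(0,1)$. As $N\to\infty$, the process $(u^N,v^N)$ converges in law in $C(\mR_+;H^{-\eps}\times H^{-2-\eps})$. The limit $(u,v)$ has the following properties.
\begin{itemize}
\item[(i)] Its law does not depend on $\Pi$.
\item[(ii)] It is a stationary Markov process. Its law at each time is the Gibbs measure $\rho:=\lim_N\rho^N$.
\item[(iii)] It can be realized as a weak solution of \eqref{kin} which satisfies Krylov's estimate: there are $c,C>0$ such that for $|t-r|\leq1$ and all smooth $\varphi$,
\begin{align}\label{krylov}
\|\<A_t-A_r,\varphi\>\|_{L^2(\Omega)}\leq C|t-r|^{\frac12+c}\|\varphi\|_{H^1}.
\end{align}
\end{itemize}
\end{theorem}

\begin{remark}\rm
By \eqref{krylov}, $\<A,\varphi\>$ has zero quadratic variation, so the nonlinearity creates no additional noise in the limit. Reweighting the initial value gives a global weak solution for every initial law that has a bounded density with respect to $\rho$.
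\end{remark}

\begin{remark}\rm
The convergence is in law. We do not prove convergence in probability, which is known in the smaller ranges of \cite{ORSW,Zine}. The uniqueness in Theorem \ref{main2} is that of the limit; we do not prove uniqueness among all weak solutions. The proof uses the damping and the noise, and it says nothing about $\beta^2\geq6\pi$.
\end{remark}

The theorem goes beyond earlier work in two respects.
\begin{itemize}
\item The largest range in the literature that we know of is $\beta^2<2\pi\big(1+\frac{3\sqrt{241}-41}{244}\big)\approx2.046\pi$, see \cite{Zine}. Theorem \ref{main2} reaches the critical value $6\pi$.
\item It includes $4\pi\leq\beta^2<6\pi$, where the drift has no meaning at a fixed time and the Gibbs measure is singular with respect to $\nu$ (see \cite{GM}).
\end{itemize}

\subsection{Background and motivation}

Equation \eqref{SG} is the canonical stochastic quantization \cite{RSS} of the sine-Gordon field. Its parabolic counterpart is locally well-posed for $\beta^2<8\pi$ by the work of Hairer and Shen \cite{HS} and of Chandra, Hairer and Shen \cite{CHS}. Bringmann and Cao \cite{BC} proved global well-posedness for $\beta^2<6\pi$. The wave propagator gains only one derivative, and much less is known. In \cite{ORSW}, Oh, Robert, Sosoe and Wang constructed the Gibbs dynamics of \eqref{SG} for $\beta^2<2\pi$ and asked about $2\pi\leq\beta^2<4\pi$. In \cite{Zine}, Zine passed $2\pi$ by a physical space version of the Fourier restriction norm method, and identified $6\pi$ as a critical threshold of the model. For exponential nonlinearities see Forlano and Zine \cite{FZ}.

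The thresholds can be read off from the linear dynamics. There the covariance of the Wick exponential at space-time distance $r$ is of order $r^{-\beta^2/2\pi}$. Its local integrability gives three cases:
$$\beta^2<4\pi\text{: in space};\qquad 4\pi\leq\beta^2<6\pi\text{: in space-time only};\qquad\beta^2\geq6\pi\text{: in neither}.$$

Our setting and our notion of weak solution are modeled on the work of Chen, Hao and Zhang \cite{CHZ} on finite-dimensional kinetic SDEs with a distributional drift $b$. They observe that, when $\operatorname{div}_vb$ is controlled, the singular part of $b\cdot\nn_vh$ can be written as a divergence, so that only one velocity derivative of $h$ is needed. This takes the Kolmogorov equation far beyond the range where the product is classically defined. Weak solutions then come from Krylov's estimate, without a Zvonkin transformation.

We likewise use the Kolmogorov equation and Krylov's estimate for \eqref{kin}, whose singular drift does not depend on $v$. The drift cancels in the $L^2$ identity for the Kolmogorov equation, and this gives one velocity derivative. The contribution of each scale to the drift term is an exact divergence, see \eqref{div}. The Schauder estimates of \cite{CHZ} are not available here. We replace them by an interaction Morawetz estimate, in the spirit of \cite{CKSTT,PV}, for the derivatives of $h$. These solve many-particle wave equations, and two waves with different velocities spend little time at the same point. This gains half a derivative, which is the difference between $4\pi$ and $6\pi$.

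Several other ingredients are borrowed. The expansion of the effective potential is due to Brydges and Kennedy \cite{BK} and, up to $6\pi$, to Bauerschmidt and Bodineau \cite{BB}; we reprove it for our cutoffs. Commutators with the Ornstein--Uhlenbeck semigroup were used by Ambrosio and Figalli \cite{AF}. The mixed multiplier in Lemma \ref{mult} comes from hypocoercivity \cite{Vil}. Gubinelli and Perkowski \cite{GP} used $L^2$ estimates for the generator to treat the stochastic Burgers equation.

\subsection{Structure of the paper}

Section \ref{sec2} joins \eqref{trunc} to a smooth system through a one-parameter family of kinetic SDEs. Section \ref{sec3} estimates their Kolmogorov equations. Section \ref{sec4} proves Krylov's estimate, existence, and uniqueness of the limit.

Constants in $\lesssim$ may depend on $\beta,\gamma,\Pi$, on fixed exponents and on orders of derivatives. They never depend on $N$, on frequency scales, or on the parameters $\ell,\mu,T$ below. We also use the following notation.
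\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(\mT^2)$, $\tau_x$ is translation by $x$, and $\<\xi\>:=(1+|\xi|^2)^{1/2}$.
\item A multiplier and its symbol have the same name. On tensors, a subscript $j$ indicates the variable on which a multiplier acts.
\item Tensors carry the Hilbert--Schmidt norm $|\cdot|$. Complex inner products are antilinear in the first argument.
\end{itemize}

\section{Preliminaries}\label{sec2}

From now on $\beta^2<6\pi$, and
$$\alpha_0:=\frac{\beta^2}{4\pi},\qquad\alpha:=\alpha_0\vee\frac54,\qquad s:=\frac32-\alpha\in\Big(0,\frac14\Big],\qquad\delta:=\frac s{10}.$$
Let $\mV$ be the space of real trigonometric polynomials with frequencies $|\xi|\leq N$, with the $L^2$ inner product. The other modes of \eqref{trunc} evolve linearly and independently, so we mostly work on $\mV^2$. For $\ell\geq0$ put
$$\chi=\chi_\ell:=\Pi_N\e^{-\ell\La},\qquad\la=\la(\ell):=(\ell+N^{-2})^{-1/2}.$$
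We always assume $\ell,N^{-2}\leq\ell_0$, where $\ell_0\leq1/8$ is fixed in Proposition \ref{BK}. The symbols $\chi(\la\,\cdot)$ are bounded in the Schwartz space, and $|1-\chi(\xi)|\lesssim\<\xi\>^2/\la^2$. So, with $\Gamma_\ell:=\chi^2\delta_0$ and for all $j,p$,
\begin{align}\label{ker}
\begin{gathered}
|\nn^j(\chi\delta_0)(x)|+|\nn^j\Gamma_\ell(x)|\lesssim\la^{2+j}(1+\la|x|)^{-p},\\
\varsigma_\ell:=\<\chi\delta_0,\La^{-1}\chi\delta_0\>=\tfrac1{2\pi}\log\la+O(1).
\end{gathered}
\end{align}
In particular $|\Theta[\chi]|\asymp\la^{\alpha_0}$.

\subsection{Effective potentials}

We identify a configuration $(\sigma_j,x_j)_{j\leq n}\in(\{\pm1\}\times\mT^2)^n$ with the measure $\eta=\sum_j\sigma_j\delta_{x_j}$. Its charge is $\sum_j\sigma_j$. The symbol $\int\dif\eta$ stands for the sum over the signs and the integral over the points. Set $\Gamma_\ell(\eta,\eta'):=\<\chi\eta,\chi\eta'\>$. Define $w_1:=-z_\ell$ with $z_\ell:=\frac\gamma{2\beta}\e^{\beta^2\varsigma_\ell/2}$. For $n\geq2$ define $w_n=w_n(\ell,\eta)$ by $w_n(0,\cdot)=0$ and
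\begin{align}\label{wn}
\p_\ell w_n=-\beta^2\Gamma_\ell(\eta,\eta)w_n+\beta^2\operatorname{Sym}\sum_{j=1}^{n-1}\Gamma_\ell(\eta',\eta'')w_j(\eta')w_{n-j}(\eta'').
\end{align}
Here $\eta'$ consists of the first $j$ points, $\eta''$ consists of the others, and $\operatorname{Sym}$ averages over permutations. Equation \eqref{wn} also holds for $n=1$, and each $w_n$ is translation invariant. The effective potential is
$$V_\ell(\phi):=\sum_{n\geq1}\int w_n(\ell,\eta)\e^{i\beta\eta(\phi)}\dif\eta,\qquad\phi\in C(\mT^2).$$
Let $\fd(\eta):=1\wedge\la|x_1-x_2|$ if $\eta$ is a pair of charge zero, and $\fd(\eta):=n$ otherwise. Put $|w_n|_\ell:=\int|w_n|\,\fd\,\dif\eta$. The weight is chosen so that
\begin{align}\label{dip}
\|\eta*f\|_p\lesssim\fd(\eta)\big(\|f\|_p+\la^{-1}\|\nn f\|_p\big).
\end{align}

\begin{proposition}\label{BK}
If $\ell_0$ is small enough, then for all $m\geq1$ and $j\geq0$,
\begin{align}\label{BKbound}
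\sum_{n\geq m}n^j|w_n|_\ell\lesssim\la^{2-m(2-\alpha_0)}.
\end{align}
For $n\leq3$, the bound $|w_n|_\ell\lesssim\la^{2-n(2-\alpha_0)}$ remains true if the integrand is multiplied by any power of $1+\la\diam\eta$. For fixed $\ell>0$, each $w_n$ converges in $|\cdot|_\ell$ as $N\to\infty$, and the limit does not depend on $\Pi$.
\end{proposition}

\begin{proof}
Let $C(x):=2\beta^2\int_0^\ell\Gamma_r(x)\dif r$. Use $\la'=\la(r)\in[\la,N]$ as the variable of integration, so that $|\dif r|=2\la'^{-3}\dif\la'$. We apply \eqref{ker}, and we use $\Gamma_r(x)=\Gamma_r(0)+O(\la'^3|x|)$ when $\la'|x|\leq1$. This gives
\begin{align}\label{C}
\begin{gathered}
C(x)=2\alpha_0\log_+\frac{N\wedge|x|^{-1}}\la+O(1),\qquad|\nn C(x)|\lesssim|x|^{-1}(1+\la|x|)^{-p},\\
|C(x)|\lesssim(\la|x|)^{-p}\quad\text{for }\la|x|\geq1.
\end{gathered}
\end{align}
Write $C_{ij}:=C(x_i-x_j)$, $r_{ij}:=\la|x_i-x_j|$ and $f_{ij}:=\e^{-\sigma_i\sigma_jC_{ij}}-1$. For $n=2,3$ the solutions of \eqref{wn} are the Mayer coefficients
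$$w_2=-\frac{z_\ell^2}2f_{12},\qquad w_3=-\frac{z_\ell^3}6\big(f_{12}f_{13}+f_{12}f_{23}+f_{13}f_{23}+f_{12}f_{13}f_{23}\big).$$
By \eqref{C}, $|f_{ij}|\lesssim(1+r_{ij})^{-p}$ for equal signs, and $|f_{ij}|\lesssim r_{ij}^{-2\alpha_0}(1+r_{ij})^{-p}$ for opposite signs. Since $2\alpha_0<3$, this settles $n=2$, and also $n=3$ with equal signs. In the remaining case we may assume $\sigma_1=\sigma_3=-\sigma_2$ and $r_{12}\leq r_{23}$. Then $r_{13}\leq2r_{23}$, so $C_{23}-C_{13}$ is bounded from above. The bracket in $w_3$ equals $f_{12}(\e^{C_{23}-C_{13}}-1)+f_{13}f_{23}$. Using the bound on $\nn C$ when $r_{12}\leq r_{23}/2$, we see that it is at most a constant times
$$\big(r_{12}^{1-2\alpha_0}r_{23}^{-1}+r_{23}^{-2\alpha_0}\big)(1+r_{23})^{-p}.$$
For large $p$, the integral of this over $\{r_{12}\leq r_{23}\}$ is $O(\la^{-4})$. This proves the bounds for $n\leq3$.

Let $n\geq4$. We have $\Gamma_\ell(\eta,\eta)\geq0$, and \eqref{dip} gives $\int|\Gamma_\ell(\eta',\tau_x\eta'')|\dif x\lesssim\fd(\eta')\fd(\eta'')$. Duhamel's formula and translation invariance yield
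$$|w_n|_\ell\leq C_0n\int_0^\ell\sum_{j=1}^{n-1}|w_j|_r|w_{n-j}|_r\,\dif r.$$
Since $4(2-\alpha_0)>2$, we have $\int_0^\ell\la(r)^{4-n(2-\alpha_0)}\dif r\lesssim n^{-1}\la^{2-n(2-\alpha_0)}$. Also $\sum_jj^{-2}(n-j)^{-2}\lesssim n^{-2}$. By induction,
$$|w_n|_\ell\leq c_0n^{-2}M_0^n\la^{2-n(2-\alpha_0)},$$
where we first take $c_0$ small and then $M_0$ large enough to cover $n\leq3$. We choose $\ell_0$ so that $M_0\la^{\alpha_0-2}\leq1/2$. Then \eqref{BKbound} follows.

As $N\to\infty$, the quantities $z_\ell$, $\Gamma_\ell$ and $C(x)$, $x\neq0$, have limits that do not depend on $\Pi$. Dominated convergence gives the last claim for $n\leq3$, and then for $n\geq4$ by induction in Duhamel's formula.
\end{proof}

For fixed $N$, the function $V_\ell$ is real and bounded, with bounded derivatives. By \eqref{wn} it solves Polchinski's equation
\begin{align}\label{pol}
\p_\ell\e^{-V_\ell}=\tr(\chi^2\nn^2\e^{-V_\ell}).
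\end{align}
For smooth real $\varphi$ set
$$F(u):=\chi\nn V_\ell(\chi u),\qquad O_\varphi(u):=\<\nn V_\ell(\chi u),\varphi\>.$$
Averaging over translations of $\eta$ and using \eqref{dip} and \eqref{BKbound}, we get
\begin{align}\label{F}
\|F-\gamma\chi\im\Theta[\chi]\|_\infty\lesssim\la^{2\alpha_0-2},\qquad\|F\|_\infty\lesssim\la^{\alpha_0},\qquad|O_\varphi|\lesssim\la^{\alpha_0}\|\varphi\|_{H^1}.
\end{align}
In the same way, for Hilbert space valued $f,g$,
\begin{align}\label{Hess}
\sum_{n\geq m}n^j\int|w_n||\eta(f)||\eta(g)|\dif\eta\lesssim\la^{2-m(2-\alpha_0)}\big(\|f\|_2+\la^{-1}\|\nn f\|_2\big)\|g\|_2 .
\end{align}

\subsection{The divergence identity}

On $\mV^2$ let $\dif\rho_\ell\propto\e^{-V_\ell(\chi u)}\dif\nu$. We write $\mE=\mE_\ell$ for integration against $\rho_\ell$ and $\|\cdot\|$ for the norm of $L^2(\rho_\ell)$. Let $P_t=P_{\ell,t}$ be the semigroup generated by
$$\cL:=\cL_0-F\cdot\nn_v,\qquad\cL_0:=\Delta_v-v\cdot\nn_v+v\cdot\nn_u-\La u\cdot\nn_v .$$
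At $\ell=0$ this is \eqref{trunc}. The measure $\rho_\ell$ is invariant, and
\begin{align}\label{energy}
\|P_th\|^2+2\int_0^t\|\nn_vP_rh\|^2\dif r=\|h\|^2,\qquad P_t^*=\cS P_t\cS,
\end{align}
where $\cS h(u,v):=h(u,-v)$. The adjoint of $\nn_u$ is the divergence $\nn_u^*Z=-\operatorname{div}_uZ+(\La u+F)\cdot Z$. For fixed $N$, the drift of $\cL$ is a linear map plus a $C_b^\infty$ map. All functions below are therefore smooth with derivatives of polynomial growth, which justifies the differentiations and the integrations by parts. Define
$$\cO:=\Delta_u-\La u\cdot\nn_u+\tr(\La\nn_v^2)-\La v\cdot\nn_v,\qquad\cM:=\p_\ell+\cO .$$

\begin{lemma}\label{flow}
We have $\frac{\dif}{\dif\ell}\mE_\ell h=\mE_\ell\cM h$, and hence $\mE_{\ell+r}h=\mE_\ell\e^{r\cO}h$ if $h$ does not depend on $\ell$. Moreover,
\begin{align}\label{div}
\cM O_\varphi=-2\nn_u^*\nn_uO_\varphi,\qquad[\cM,\cL]h=2\nn_u^*(\nn F\,\nn_vh).
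\end{align}
\end{lemma}

\begin{proof}
By \eqref{pol} and $\p_\ell\chi=-\La\chi$, the function $f_\eps:=\e^{-V_\ell(\chi u+\eps\varphi)}$ solves $\p_\ell f_\eps=\cO f_\eps$. Since $\cO$ is symmetric in $L^2(\nu)$, the case $\eps=0$ gives the first claim. Differentiating at $\eps=0$ gives $\p_\ell O_\varphi=\cO O_\varphi-2F\cdot\nn_uO_\varphi$, which is the first identity in \eqref{div}. Since $\<F,\varphi\>=O_{\chi\varphi}$, it follows that $\cM F=-2\nn_u^*\nn F-\La F$.

On each Fourier mode, $\cO$ is a multiple of the Gaussian number operator, so it commutes with $\cL_0$. Also $[\cO,\nn_v]=\La\nn_v$. Therefore
$$[\cM,F\cdot\nn_v]h=(\cM F+\La F)\cdot\nn_vh+2\tr(\nn F\,\nn_u\nn_vh)=-2\nn_u^*(\nn F\,\nn_vh).\qedhere$$
\end{proof}

\begin{lemma}\label{mom}
For $\eps>0$ and $p\geq2$ we have $\mE\|u\|_{H^{-\eps}}^p\lesssim1$.
\end{lemma}

\begin{proof}
Let $u_K$ be the part of $u$ with $K\leq\<\xi\><2K$. It suffices to bound $\mE\|u_K\|_2^p$ uniformly in $K\geq1$. If $\ell\geq\ell_0K^{-2}$, then $\la\lesssim K$. The identity $\mE\nn_u^*(\|u_K\|_2^{p-2}u_K)=0$ and \eqref{F} then give
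$$K^2\mE\|u_K\|_2^p\lesssim K^2\mE\|u_K\|_2^{p-2}+K^{\alpha_0}\mE\|u_K\|_2^{p-1},$$
and the bound follows. If $\ell<\ell':=\ell_0K^{-2}$, Lemma \ref{flow} shows that a sample of $u$ under $\rho_{\ell'}$ is obtained from a sample under $\rho_\ell$ by applying $\e^{-(\ell'-\ell)\La}$ and adding an independent centered Gaussian. Jensen's inequality reduces this case to the first one.
\end{proof}

\subsection{Integration by parts}

Let $\mu\in[\sqrt\la,\la]$ be an auxiliary mass, and set
$$\om:=(\mu^2-\Delta)^{1/2},\qquad\sD_\pm:=\mu^{-1}\big(\om^{1/2}\nn_v\mp i\om^{-1/2}\nn_u\big).$$
The gradient $\sD=(\sD_+,\sD_-)$ takes values in $\fH:=L^2(\mT^2\times\{\pm\};\mathbb C)$, and
\begin{align}\label{uv}
\nn_v=\tfrac\mu2\om^{-1/2}(\sD_++\sD_-),\qquad\nn_u=\tfrac{i\mu}2\om^{1/2}(\sD_+-\sD_-).
\end{align}
Fix a smooth radial nonincreasing $\psi$ with $\psi=1$ for $|\xi|\leq1$ and $\psi=0$ for $|\xi|\geq2$. Put $\psi_K:=\psi(\cdot/K)$ and $\epsilon_K:=(1+K/\la)^{-1}$.

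Let $(a_r)$ be a $C^1$ path in $\mV$. Then $\p_r\Theta(a_r)=i\beta\,\La^{-1}\dot a_r\cdot(\La u-\nn_u)\Theta(a_r)$. Integration by parts gives, for scalar $Y$,
\begin{align}\label{stein}
\frac{\dif}{\dif r}\mE[\Theta(a_r)Y]=i\beta\,\mE\big[\Theta(a_r)\,\La^{-1}\dot a_r\cdot(\nn_uY-FY)\big].
\end{align}

\begin{lemma}\label{step}
Let $(a_r)_{r\in[0,1]}$ be an affine path in $\mV$ with $\|a_r\|_1\lesssim1$, $\|\dot a\|_1\leq\epsilon^2\lesssim1$ and $|\Theta(a_r)|\leq\mathsf a$. Suppose that $\dot a$ has frequencies in $M\leq|\xi|\leq4M$, where $M\geq\mu$. For $\kappa\in L^2(\mT^2)$ let
\begin{align*}
G&:=\int\kappa(x)\big(\Theta(\tau_xa_1)-\Theta(\tau_xa_0)\big)\dif x,\\
G'_r&:=\int\kappa(x)\Theta(\tau_xa_r)\<F,\tau_x\La^{-1}\dot a\>\dif x .
\end{align*}
Then, for Hilbert space valued $Y$,
$$\|GY\|\lesssim\epsilon\,\mathsf a\|\kappa\|_2\big(M^{-1}\|Y\|+\mu M^{-3/2}\|\sD Y\|\big)+\sup_r\|G'_rY\| .$$
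\end{lemma}

\begin{proof}
Let $\zeta_r:=\int\kappa(x)\Theta(\tau_xa_r)\tau_x\La^{-1}\dot a\,\dif x$. By \eqref{stein},
$$\|GY\|^2=i\beta\int_0^1\mE\big[\zeta_r\cdot(\nn_u-F)(\bar G|Y|^2)\big]\dif r .$$
We have $\|\zeta_r\|_2\lesssim\epsilon^2\mathsf aM^{-2}\|\kappa\|_2$, $\|\nn_uG\|_2\lesssim\mathsf a\|\kappa\|_2$ and $\zeta_r\cdot F=G_r'$. By \eqref{uv}, $|\zeta_r\cdot\nn_u|Y|^2|\lesssim\mu M^{1/2}\|\zeta_r\|_2|\sD Y||Y|$. Hence
$$\|GY\|^2\lesssim\epsilon^2\mathsf a^2M^{-2}\|\kappa\|_2^2\|Y\|^2+\Big(\epsilon^2\mathsf a\mu M^{-3/2}\|\kappa\|_2\|\sD Y\|+\sup_r\|G_r'Y\|\Big)\|GY\|,$$
which gives the claim.
\end{proof}

\begin{lemma}\label{force}
If $K\geq\mu$, $\|\kappa\|_1\leq1$ and $\|\kappa\|_2\leq K$, then
$$\|\<F,\kappa\>Y\|\lesssim\big(K\la^{\alpha-1}+K^{\alpha-2}\la^\alpha\big)\|Y\|+\mu K^{\alpha-1/2}\|\sD Y\| .$$
\end{lemma}

\begin{proof}
We may take $\kappa$ real. Since $\la^{2\alpha-2}\leq K\la^{\alpha-1}$, by \eqref{F} it suffices to treat $\int(\chi\kappa)\Theta[\chi]\dif x$. Write
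$$\Theta[\chi]=\Theta[\chi\psi_K]+\sum_{M=K,2K,4K,\dots}\big(\Theta[\chi\psi_{2M}]-\Theta[\chi\psi_M]\big).$$
The first term is $O((K\wedge\la)^\alpha)$, which is $O(K\la^{\alpha-1})$. To the other terms apply Lemma \ref{step}, with $\epsilon\lesssim\epsilon_M$, $\mathsf a\lesssim M^\alpha$ and $|G_r'|\lesssim M^{\alpha-2}\la^\alpha$. Since $1<\alpha<3/2$, the sum over $M$ gives the claim.
\end{proof}

The next lemma is needed only to identify the drift in \eqref{drift}.

\begin{lemma}\label{wick}
There is $c>0$ such that $\|O_\varphi-\gamma\<\im\Theta[\chi],\varphi\>\|\lesssim\la^{-c}\|\varphi\|_{C^1}$.
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{C^1}\leq1$ and $\mu=\sqrt\la$. We must bound the terms $n\geq2$ of $O_\varphi$. By Proposition \ref{BK}, the pairs of charge zero contribute $O(\la^{2\alpha_0-3})$ and the terms $n\geq4$ contribute $O(\la^{4\alpha_0-6})$. The remaining terms are integrals against $w_n$, over configurations with $x_1=0$, of
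$$I(a):=\int\kappa(x)\e^{i\beta\<u,\tau_xa\>}\dif x,\qquad a=\chi\eta,\quad\kappa(x)=(\tau_x\eta)(\varphi),\quad\|\kappa\|_\infty\leq3 .$$
Call $a\in\mV$ a cluster of charge $q$ and radius $R\geq1/\la$ if $\|a\|_1\lesssim1$ and $|\int a\e^{-i\xi\cdot x}\dif x-q|\lesssim R\<\xi\>$. The function $\chi\eta$ is a cluster of radius $\la^{-1}+\diam\eta$. Let $\varpi:=\la^{-1/2}$ if $\alpha_0\geq5/4$, and $\varpi:=1$ otherwise. We claim that
\begin{align}
\|I(a)\|&\lesssim\varpi(\la R)^{\alpha_0}&&\text{for clusters with }|q|\geq1,\label{odd}\\
\|I(\chi\eta)\|&\lesssim(\la^{-1}+\varpi\la^{\alpha_0-2})(\la R)^6&&\text{for pairs with $|q|=2$, if }\alpha_0\geq1.\label{two}
\end{align}
Granting this, the triples contribute $O(\varpi\la^{3\alpha_0-4})$. The charged pairs contribute $O(\la^{2\alpha_0-3}+\varpi\la^{3\alpha_0-4})$ if $\alpha_0\geq1$, and trivially $O(\la^{2\alpha_0-2})$ if $\alpha_0<1$. All of these are negative powers of $\la$.

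Both claims are trivial if $R>\la^{-1/2}$. Otherwise let $L:=1/R$, and for $M=2^{-n}L\geq\sqrt\la$, $n\geq0$, put $a_M:=(1-\psi_L+\psi_M)a$. Thus $a_L=a$. Let $a_{M,r}$ be the affine path from $a_M$ to $a_{2M}$. It is obtained from $a$ by a multiplier with values in $[0,1]$ which vanishes for $4M\leq|\xi|\leq L$. Hence $|\Theta(a_{M,r})|\lesssim(RM)^{q^2\alpha_0}|\Theta(a)|$. Lemma \ref{step} with $Y=1$ gives
\begin{align}\label{I}
\|I(a)\|\lesssim(R\sqrt\la)^{q^2\alpha_0}+\sum_{M<L}(RM)^{q^2\alpha_0}\Big(M^{-1}+\sup_r\|I'_{M,r}\|\Big),
\end{align}
where
$$I'_{M,r}:=\int\kappa(x)\e^{i\beta\<u,\tau_xa_{M,r}\>}\<F,\tau_x\zeta_M\>\dif x,\qquad\zeta_M:=\La^{-1}(\psi_{2M}-\psi_M)a .$$
For \eqref{odd} we may assume $\alpha_0=\alpha$. By Lemma \ref{force}, $\|I'_{M,r}\|\lesssim M^{-1}\la^{\alpha-1}+M^{\alpha-4}\la^\alpha$. So the right side of \eqref{I} is at most a constant times $(\la R)^\alpha(\la^{-\alpha/2}+\la^{\alpha-2})$, which proves \eqref{odd}.

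For \eqref{two}, we use \eqref{F} to write
$$\<F,\tau_x\zeta_M\>=\gamma\int(\chi\zeta_M)(y)\im\Theta[\chi](x+y)\dif y+O(\la^{2\alpha_0-2}M^{-2}).$$
Here $|\chi\zeta_M(y)|\lesssim(1+M|y|)^{-4}$. Moreover, $a_{M,r}\pm\chi\delta_y$ is a cluster of odd charge and radius $M^{-1}+|y|$. By \eqref{odd},
$$\|I'_{M,r}\|\lesssim\varpi\la^{2\alpha_0}M^{-2-\alpha_0}+\la^{2\alpha_0-2}M^{-2}.$$
Insert this in \eqref{I} with $q^2=4$. The sum is dominated by $M\asymp1/R$, and \eqref{two} follows.
\end{proof}

\section{Kolmogorov equations with distributional drifts}\label{sec3}

Fix $T\leq1$, a smooth real $\varphi$ and $\vartheta\in\{0,1\}$. Let $\chi':=\e^{-\ell'\La}\chi$ for some $\ell'\geq0$; constants will not depend on $\ell'$. We study
\begin{align}\label{kol}
\p_th=\cL h+O_\varphi-\vartheta b_\varphi\ \text{ on }[0,T],\qquad h_0\in C_b^\infty(\mV^2),\qquad b_\varphi:=\gamma\<\im\Theta[\chi'],\varphi\>.
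\end{align}
Let $\|\cdot\|_T$ be the norm of $L^2([0,T]\times\mV^2,\dif t\,\dif\rho_\ell)$. The tensor $Y^k:=\sD^kh\in\fH^{\otimes k}$ is a symmetric function of $k$ variables $(x_j,\sigma_j)\in\mT^2\times\{\pm\}$.

A small number $\theta>0$ will be fixed in Lemma \ref{core}. Choose a finite set $\mathcal Z\subset\mZ^2\setminus\{0\}$ such that the strips $\{y:|e\cdot y|<\theta|e|\}$, $e\in\mathcal Z$, cover the closed unit disc. A \emph{block} is a smooth real symbol $p$ which, for some $M\geq\mu$, is supported in $\{M/4\leq\om\leq4M\}$ and satisfies $|\nn^jp|\leq M^{-j}$ for $j\leq20$. It is called
\begin{itemize}
\item \emph{$e$-slow} if $|e\cdot\xi|\leq\theta|e|\om(\xi)$ on its support;
\item \emph{$e$-fast} if, for one choice of sign, $\pm e\cdot\xi\geq2\theta|e|\om(\xi)$ on its support.
\end{itemize}
For a tensor $Z$ with two distinguished variables $x_1,x_2$, let
$$[Z]_e:=\sup_w\big\|w(e\cdot(x_1-x_2))^{1/2}Z\big\|_T,$$
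where $w$ runs over the smooth probability densities on $\mR/2\pi\mZ$. Define
\begin{gather*}
X_0=D_0:=\|\nn_vh\|_T+\sqrt T\|\varphi\|_2,\qquad D_k:=\|\nn_vY^k\|_T,\qquad d_k:=\|Y^k_0\|,\\
X_k:=\sup_{t\leq T}\|Y^k_t\|+D_k+\mu\|\om_1^{-1/2}Y^k\|_T+\sup_{e,p,p'}[p_1p'_2Y^k]_e\qquad(k\geq1).
\end{gather*}
The last supremum is over $e\in\mathcal Z$, $e$-fast $p$ and $e$-slow $p'$, and it is omitted if $k=1$. All these quantities are finite for fixed $N$. A bar denotes the maximum over indices up to $k$, as in $\bar X_k=\max_{j\leq k}X_j$.

\begin{theorem}\label{pde}
Let $\mu=\sqrt\la$. For every $k$ there is $k'$ such that $\bar X_k\lesssim D_0+\bar d_{k'}$.
\end{theorem}

The proof needs three lemmas, which hold for all $\mu\in[\sqrt\la,\la]$. An operator $B$ on $\fH^{\otimes k}$, not depending on $(t,u,v)$, is \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(a)] $BZ(\mathbf x)=\int\mathsf b(\mathbf x,\mathbf y)Z(\mathbf x-\mathbf y)\,\mathfrak m(\dif\mathbf y)$, where $\mathsf b$ is a matrix in the signs with norm at most $1$, and $\mathfrak m$ is a positive measure of mass $\lesssim1$.
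\item[(b)] In the Fourier basis, $B$ changes each $\om(\xi_j)$ by a factor of at most $16$.
\end{itemize}
By (a), $B$ is bounded for $\|\cdot\|_T$. It is also bounded for $[\cdot]_e$, even when $Z$ has further variables and one of them is distinguished, because the class of weights $w$ is translation invariant. By (b) and almost orthogonality,
\begin{align}\label{Bw}
\mu\|\om_j^{-1/2}BY^k\|_T\lesssim X_k .
\end{align}

Let $f=f(t,u,v;x)$, $x\in\mT^2$, be a Hilbert space valued field. Its norms include the $L^2$ norm in $x$. The gradient $\sD f$ has one more variable, which we call $x_0$. Set
\begin{align*}
\|f\|_\la&:=\|f\|_T+\la^{-1}\|\nn_xf\|_T,\\
\|f\|_e&:=\|f\|_T+\|\sD f\|_T+\mu^{-1}\sup_{p\ e\text{-fast}}\big\|(p_0\sD f)|_{x_0=x}\big\|_T,\\
\|f\|_*&:=\inf\Big\{\sum_{e\in\mathcal Z}\|f^e\|_e:\ f=\sum_{e\in\mathcal Z}f^e\Big\}.
\end{align*}

\begin{lemma}\label{trace}
Let $B$ be admissible, and let $\pi$ be a symbol with $|\nn^m\pi|\lesssim\om^{-m}(1+|\xi|/\la)^{-1}$ for all $m$. Regard $f:=\mu\,\pi_j\om_j^{-1/2}BY^k$ as a field in $x=x_j$. Then
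$$\|f\|_\la\lesssim X_k,\qquad\|f\|_*\lesssim(\log\la)(X_k+X_{k+1}).$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{Bw}. A dyadic partition of unity in $\om$, and a partition of unity in $\xi/\om$ subordinate to the strips, give $1=\sum_{e,M}p^{e,M}$ with $M=\mu,2\mu,4\mu,\dots$. Each $p^{e,M}$ is a bounded multiple of an $e$-slow block. Put $f^{e,M}:=\mu\pi_j\om_j^{-1/2}Bp_j^{e,M}Y^k$. By (b), we may cut the symbol $\pi\om^{-1/2}$ off smoothly to $\om\asymp M$. Its kernel $\mathsf k$ then satisfies $|\mathsf k(y)|\lesssim\epsilon_MM^{3/2}(1+M|y|)^{-4}$. This gives
$$\|f^{e,M}\|_T+\|\sD f^{e,M}\|_T\lesssim\epsilon_M(X_k+X_{k+1}).$$
Moreover $\|\mathsf k\|_1|\mathsf k(y)|\lesssim\epsilon_M^2w(e\cdot y)$ for some smooth probability density $w$. By the Cauchy--Schwarz inequality, for $e$-fast $p$,
$$\mu^{-1}\big\|(p_0\sD f^{e,M})|_{x_0=x_j}\big\|_T\lesssim\epsilon_M[Bp_0p_j^{e,M}Y^{k+1}]_e\lesssim\epsilon_MX_{k+1},$$
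where the distinguished variables are $x_0$ and $x_j$. Finally, $\sum_M\epsilon_M\lesssim\log\la$.
\end{proof}

For a configuration $\eta$ let $\sJ\eta:=(\pm\beta\mu^{-1}\om^{-1/2}\chi\eta)\in\fH$, so that $\sD\e^{i\beta\eta(\chi u)}=\e^{i\beta\eta(\chi u)}\sJ\eta$. Since $\sum_\xi\chi^2/\om\lesssim\la\leq\mu^2$, we have $|\sJ\eta|\lesssim n$. For fields $f,g$ and $j\geq0$ define
$$\cB_j(f,g):=\sum_{n\geq1}\int w_n(\eta)\e^{i\beta\eta(\chi u)}\big\<\eta(f),(\sJ\eta)^{\otimes j}\otimes\eta(g)\big\>\dif\eta .$$
Let $\cB_j'$ be the term $n=1$ with $\chi$ replaced by $\chi'$ everywhere, including in $w_1$ and $\sJ$. The second bound in the next lemma contains the gain of half a derivative.

\begin{lemma}\label{core}
If $\theta$ is small enough, then for $\cB\in\{\cB_j,\cB_j'\}$,
$$\int_0^T|\mE\cB(f,g)|\dif t\lesssim\min\Big\{\la^\alpha\|f\|_\la\|g\|_T,\ \mu^2\la^{-s/4}\big(\|f\|_\la+\|f\|_*\big)\|g\|_*\Big\}.$$
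\end{lemma}

\begin{proof}
The first bound follows from \eqref{Hess} and $|\Theta[\chi']|\lesssim\la^\alpha$. By \eqref{Hess}, the terms $n\geq2$ are at most a constant times $\la^{2\alpha-2}\|f\|_\la\|g\|_T$, and $\la^{2\alpha-2}\leq\mu^2\la^{-2s}$. For $n=1$ the two signs are treated alike, and $\chi'=\chi$ is allowed. So it suffices to prove, for $e,e'\in\mathcal Z$,
\begin{align}\label{goal}
\begin{gathered}
\int_0^T\!\!\int\big|\mE[\Theta[\chi'](x)Z_x]\big|\dif x\,\dif t\lesssim\mu^2\la^{-s/4}\|f\|_e\|g\|_{e'},\\
\text{where }Z_x:=\<f(x),(\sJ\delta_x)^{\otimes j}\otimes g(x)\>.
\end{gathered}
\end{align}
Assume $\|f\|_e=\|g\|_{e'}=1$. We integrate by parts only in frequencies that are fast for both $e$ and $e'$. Put
$$\angle(\xi):=\min\Big(\frac{|e\cdot\xi|}{|e||\xi|},\frac{|e'\cdot\xi|}{|e'||\xi|}\Big).$$
Let $\mathsf q:\mR^2\setminus\{0\}\to[0,1]$ be smooth, even and homogeneous of degree zero, with $\mathsf q=0$ where $\angle\leq3\theta$ and $\mathsf q=1$ where $\angle\geq4\theta$. For $K\geq\mu$ set
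$$m_K:=\chi'(1-\mathsf q+\mathsf q\psi_K),\qquad\zeta_{K,x}:=\La^{-1}(K\p_Km_K)\delta_x .$$
Then $m_K=\chi'$ for large $K$. The set $\{\mathsf q\neq1\}$ has angular measure $O(\theta)$. Hence
\begin{align}\label{amp}
|\Theta[m_K]|\lesssim K^\alpha\la^{C_1\theta}
\end{align}
with an absolute constant $C_1$. By \eqref{stein},
\begin{align*}
\mE[\Theta[\chi'](x)Z_x]&=\mE[\Theta[m_\mu](x)Z_x]\\
&\quad+i\beta\int_\mu^\infty\mE\big[\Theta[m_K](x)\,\zeta_{K,x}\cdot(\nn_uZ_x-FZ_x)\big]\frac{\dif K}K .
\end{align*}
The symbol $K\p_Km_K$ is supported in $\{K\leq|\xi|\leq2K,\ \angle\geq3\theta\}$, and there $\om\leq\sqrt2|\xi|$. So $\om^{1/2}\La^{-1}K\p_Km_K$ is $O(\epsilon_KK^{-3/2})$ times a sum of two $e$-fast blocks. The same holds with $e'$. By \eqref{uv},
$$\|\zeta_{K,x}\cdot\nn_uf(x)\|_T+\|\zeta_{K,x}\cdot\nn_ug(x)\|_T\lesssim\epsilon_K\mu^2K^{-3/2}.$$
Also $\|\zeta_{K,x}\|_1\lesssim\epsilon_KK^{-2}$ and $\|\zeta_{K,x}\|_2\lesssim\epsilon_KK^{-1}$. Lemma \ref{force} with $Y=f(x)$ gives
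$$\|\<F,\zeta_{K,x}\>f(x)\|_T\lesssim\epsilon_K\big(K^{-1}\la^{\alpha-1}+K^{\alpha-4}\la^\alpha+\mu K^{\alpha-5/2}\big).$$
By these bounds and \eqref{amp}, the left side of \eqref{goal} is at most a constant times
\begin{align*}
&\la^{C_1\theta}\Big(\mu^\alpha+\int_\mu^\infty\epsilon_K\big(\mu^2K^{-s}+(K\la)^{\alpha-1}+K^{2\alpha-4}\la^\alpha+\mu K^{2\alpha-5/2}\big)\frac{\dif K}K\Big)\\
&\qquad\lesssim\la^{C_1\theta}\big(\mu^\alpha+\mu^{2-s}+\la^{1-2s}+\mu\la^{1/2-2s}\log\la\big)\lesssim\mu^2\la^{C_1\theta-s/2},
\end{align*}
where we used $\mu\geq\sqrt\la$. We fix $\theta$ so that $C_1\theta\leq s/4$.
\end{proof}

We now differentiate \eqref{kol}. Let $\mathsf s$ be the operator on $\fH$ which exchanges the two signs, and let $H:=\sum_{j\leq k}\sigma_j\om_j$. We have $[\nn_v,\cL_0]=\nn_u-\nn_v$ and $[\nn_u,\cL_0]=-\om^2\nn_v+(\mu^2-1)\nn_v$. Therefore
\begin{align}\label{Yeq}
\p_tY^k=\cL Y^k+iHY^k-\frac12\sum_{j\leq k}(1+\mathsf s_j)Y^k+R,
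\end{align}
where
$$R=-i\,\frac{\mu^2-1}\mu\sum_{j\leq k}\sigma_j\om_j^{-1/2}\nn_vY^{k-1}+\sum_{\emptyset\neq I\subset\{1,\dots,k\}}R_I-\vartheta\sD^kb_\varphi .$$
In the first sum, the variable of $\nn_v$ is $x_j$. With $g:=\chi\nn_vh-\varphi$,
$$R_I:=-i\beta\sum_{n\geq1}\int w_n(\eta)\e^{i\beta\eta(\chi u)}(\sJ\eta)^{\otimes I}\otimes\eta(\sD^{k-|I|}g)\dif\eta .$$

\begin{lemma}\label{mult}
For $k\geq1$,
\begin{align}
X_k&\lesssim d_k+(1+\la^\alpha\mu^{-2})\bar D_{k-1},\label{crude}\\
\bar X_k&\lesssim D_0+\bar d_k+\la^{-\delta}\bar X_{k+1}.\label{fine}
\end{align}
\end{lemma}

\begin{proof}
Write $Y=Y^k$.

\emph{Step 1: the source.} Let $B$ be admissible. By \eqref{Bw}, the first sum in $R$ contributes $O(X_kD_{k-1})$ to $\int_0^T|\mE\<BY,R\>|\dif t$. Given $I$, choose $j\in I$ and put $f:=\mu\chi_j\om_j^{-1/2}BY$. Let $f_\pm$ be its components with $\sigma_j=\pm$. Then
$$\<BY,R_I\>=-i\beta^2\mu^{-2}\cB_{|I|-1}\big(f_+-f_-,\sD^{k-|I|}g\big).$$
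Likewise $\<BY,\sD^kb_\varphi\>$ is a constant times $\mu^{-2}\cB'_{k-1}(f_+-f_-,\varphi)$, where $f$ is now defined with the admissible operator $\e^{-\ell'\La_j}B$. By \eqref{uv} and Lemma \ref{trace}, for $m\leq k-1$,
$$\|\sD^mg\|_T\lesssim D_m,\qquad\|\sD^mg\|_*\lesssim(\log\la)\bar X_{k+1}.$$
Since $\la^{-s/4}\log^2\la\lesssim\la^{-2\delta}$, Lemmas \ref{trace} and \ref{core} yield
\begin{align}\label{Sigma}
\int_0^T|\mE\<BY,R\>|\dif t\lesssim\Sigma:=X_kD_{k-1}+\min\big\{\la^\alpha\mu^{-2}X_k\bar D_{k-1},\ \la^{-2\delta}\bar X_{k+1}^2\big\}.
\end{align}

\emph{Step 2: energy.} If $B$ is also self-adjoint, then \eqref{Yeq} and the invariance of $\rho_\ell$ give
\begin{align*}
\frac{\dif}{\dif t}\mE\<Y,BY\>&=-2\mE\<\nn_vY,B\nn_vY\>+\mE\<Y,i[B,H]Y\>\\
&\quad+\operatorname{Re}\mE\Big\<BY,2R-\sum_j(1+\mathsf s_j)Y\Big\>.
\end{align*}
Take $B=\mathrm{Id}$. Since $1+\mathsf s_j\geq0$, we get $\sup_t\|Y_t\|^2+D_k^2\lesssim d_k^2+\Sigma$. It follows that, for every self-adjoint admissible $B$,
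\begin{align}\label{comm}
\Big|\int_0^T\mE\<Y,i[B,H]Y\>\dif t\Big|\lesssim d_k^2+\Sigma .
\end{align}

\emph{Step 3: equipartition.} The operator $B:=\frac i2\mu^2\om_1^{-2}\sigma_1\mathsf s_1$ is self-adjoint. It is admissible because $\mu^2\om^{-2}$ is convolution with a probability density. We have $i[B,H]=\mu^2\om_1^{-1}\mathsf s_1$, and by \eqref{uv},
$$\mu^2\<Y,\om_1^{-1}(1+\mathsf s_1)Y\>=4|\nn_vY^{k-1}|^2 .$$
So \eqref{comm} gives $\mu^2\|\om_1^{-1/2}Y\|_T^2\lesssim D_{k-1}^2+d_k^2+\Sigma$.

\emph{Step 4: the Morawetz estimate.} Let $k\geq2$. Let $p$ be $e$-fast, $p'$ be $e$-slow, and put $\mathsf P:=p_1p_2'$. Given $w$, let $\phi$ be the primitive of $w-\frac1{2\pi}$ with mean zero, so that $|\phi|\leq2$. Multiplication by $\phi(e\cdot(x_1-x_2))$ has the matrix element $\hat\phi(n)$ between the frequencies $\xi'=(\xi_1',\xi_2')$ and $\xi=(\xi_1'+ne,\xi_2'-ne)$. For such frequencies,
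$$H(\xi)-H(\xi')=n\,\mathsf d(\xi,\xi'),\qquad
\mathsf d:=e\cdot\Big(\sigma_1\frac{\xi_1+\xi_1'}{\om(\xi_1)+\om(\xi_1')}-\sigma_2\frac{\xi_2+\xi_2'}{\om(\xi_2)+\om(\xi_2')}\Big).$$
Let $B$ act on the first two variables, with matrix elements $-\hat\phi(n)\mathsf P(\xi)\mathsf P(\xi')/\mathsf d(\xi,\xi')$. It is self-adjoint, it satisfies (b), and
$$i[B,H]=\mathsf P\Big(w(e\cdot(x_1-x_2))-\frac1{2\pi}\Big)\mathsf P .$$
To check (a), regard $\mathsf P(\xi)\mathsf P(\xi')/\mathsf d$ as a function on $\mR^8$. By the definition of fast and slow blocks, $|\mathsf d|\geq\theta|e|$ on its support. Rescale $\xi_1,\xi_1'$ by the size of $p$ and $\xi_2,\xi_2'$ by the size of $p'$. The function then has bounded support and bounded derivatives up to order $20$. Its inverse Fourier transform therefore has $L^1$ norm $\lesssim1$. So, for each pair of signs, $B$ is an integral of the operators $\tau_{\mathbf y}\,\phi(e\cdot(x_1-x_2))\,\tau_{\mathbf y'}$ against a measure of total variation $\lesssim1$. This is (a). Now \eqref{comm} gives $[\mathsf PY]_e^2\lesssim d_k^2+\Sigma$.

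Altogether $X_k^2\lesssim d_k^2+D_{k-1}^2+\Sigma$. The first alternative in \eqref{Sigma} gives \eqref{crude}. The second gives $X_k\lesssim d_k+X_{k-1}+\la^{-\delta}\bar X_{k+1}$, and \eqref{fine} follows by induction on $k$.
\end{proof}

Estimate \eqref{fine} loses a derivative. We close it by lowering the mass in finitely many steps.

\begin{proof}[Proof of Theorem \ref{pde}]
We indicate the dependence on the mass by a subscript or an argument. For $\mu\leq\mu'$ we have $\om_\mu\leq\om_{\mu'}\leq(\mu'/\mu)\om_\mu$. Since $|\sD h|^2=2\mu^{-2}(|\om^{1/2}\nn_vh|^2+|\om^{-1/2}\nn_uh|^2)$, it follows that
\begin{align}\label{mono}
|\sD_{\mu'}^kh|\leq|\sD_\mu^kh|\leq(\mu'/\mu)^{3k/2}|\sD_{\mu'}^kh|,
\end{align}
also for vector valued $h$. Let $\mathfrak a_k:=D_0+\bar d_k(\sqrt\la)$. By \eqref{mono}, it bounds the data for every mass. Call $\mu$ \emph{good} if for every $k$ there is $k'$ with $\bar X_k(\mu)\lesssim\mathfrak a_{k'}$. By \eqref{crude} and induction on $k$, the mass $\mu=\la$ is good.

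Suppose that $\mu'$ is good, and let $\mu:=\sqrt\la\vee\mu'\la^{-\delta/3}$. By \eqref{crude} and \eqref{mono}, for every $m$ there is $m'\geq m$ such that $\bar X_m(\mu)\lesssim\la^{1+\delta m/2}\mathfrak a_{m'}$. Applying \eqref{fine} $n$ times, we obtain
$$\bar X_k(\mu)\lesssim\mathfrak a_{k+n}+\la^{-n\delta}\bar X_{k+n}(\mu)\lesssim\big(1+\la^{1+\delta(k-n)/2}\big)\mathfrak a_{(k+n)'} .$$
Taking $n\geq k+2/\delta$ shows that $\mu$ is good. We reach $\sqrt\la$ after at most $1+3/(2\delta)$ steps. This number does not depend on $\la$, so neither do the constants and the indices $k'$.
\end{proof}

Theorem \ref{main1} is the case $\ell=0$, $\varphi=0$. Indeed, $D_0\leq\|h_0\|$ by \eqref{energy}, and $d_k\lesssim1$ for a fixed cylinder function. We will use Theorem \ref{pde} together with the following bound for the right sides of \eqref{div}.

\begin{corollary}\label{flux}
Let $\mu=\sqrt\la$. Let $h$ solve \eqref{kol}, and let $\tilde h$ solve an equation of the same form. If $g_t=\tilde h_t$ or $g_t=\cS\tilde h_{T-t}$, then
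$$\int_0^T\Big(\big|\mE\<\nn_ug,\nn F\,\nn_vh-\nn_uO_\varphi\>\big|+\big|\mE\<\nn_ug,\nn_ub_\varphi\>\big|\Big)\dif t\lesssim\la^{2-\delta}\bar X_2(\tilde h)\bar X_2(h).$$
\end{corollary}

\begin{proof}
The two inner products equal $-\beta^2\cB_0(\chi\nn_ug,\chi\nn_vh-\varphi)$ and $-\beta^2\cB_0'(\chi'\nn_ug,\varphi)$. The norms $\|\cdot\|_\la$ and $\|\cdot\|_*$ are invariant under time reversal. They are also invariant under $\cS$, because $\sD_\pm\cS=-\cS\sD_\mp$. By \eqref{uv} and Lemma \ref{trace} with $\pi=\chi\om/\la$, both norms of $\chi\nn_ug$ and of $\chi'\nn_ug$ are $O(\la\log\la)\bar X_2(\tilde h)$. Also $\|\chi\nn_vh-\varphi\|_*+\|\varphi\|_*\lesssim(\log\la)\bar X_2(h)$. Now apply Lemma \ref{core}.
\end{proof}

\section{Solvability of the hyperbolic sine-Gordon model}\label{sec4}

In this section $\mu=\sqrt\la$. The bound in Corollary \ref{flux} is integrable in $\ell$, uniformly in $N$:
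\begin{align}\label{int}
\int_0^{\ell_1}\la^{2-\delta}\dif\ell\lesssim\ell_1^{\delta/2},\qquad0<\ell_1\leq\ell_0 .
\end{align}
This lets us compare \eqref{trunc} with the smooth system at $\ell=\ell_1$.

\subsection{Krylov's estimate}

Let $A^N_t:=\gamma\int_0^t\Pi_N\im\Theta[\Pi_N](u^N_r)\dif r$.

\begin{lemma}\label{kry}
There is $c>0$ such that, for $T\leq1$ and smooth real $\varphi$,
\begin{align}\label{kry1}
\bE\<A_T^N,\varphi\>^2\lesssim T^{1+c}\|\varphi\|_{H^1}^2 .
\end{align}
If moreover $\Pi_N\varphi=\varphi$ and $N^{-2}\leq\ell_1\leq\ell_0$, then
\begin{align}\label{kry2}
\bE\Big|\<A^N_T,\varphi\>-\gamma\int_0^T\big\<\im\Theta[\Pi_N\e^{-2\ell_1\La}](u^N_r),\varphi\big\>\dif r\Big|^2\lesssim\ell_1^c\|\varphi\|_{C^1}^2 .
\end{align}
\end{lemma}

\begin{proof}
For $\ell\leq\ell_1$ take $\chi':=\chi_{2\ell_1-\ell}$ and $Q:=O_\varphi-\vartheta b_\varphi$. Since $\p_\ell\chi'=\La\chi'$, direct differentiation gives $\cM b_\varphi=0$. Let $\cV(\ell)$ be the second moment of $\int_0^TQ(u_t)\dif t$ for the stationary process generated by $\cL$. The function $h_t:=\int_0^tP_rQ\dif r$ solves \eqref{kol} with $h_0=0$, and
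$$\cV=2\int_0^T\mE[Qh_t]\dif t=\|h_T\|^2+2\|\nn_vh\|_T^2 .$$
So Theorem \ref{pde} gives $\bar X_2(h)^2\lesssim\cV+T\|\varphi\|_2^2$. By Lemma \ref{flow},
\begin{gather*}
\cM(Qh)=(\cM Q)h+2\nn_uQ\cdot\nn_uh+Q\cM h,\qquad\cM Q=-2\nn_u^*\nn_uO_\varphi,\\
\cM h_t=2\int_0^tP_{t-r}\nn_u^*\big(\nn F\,\nn_vh_r-\nn_uO_\varphi\big)\dif r .
\end{gather*}
Since $\cS Q=Q$, we have $\int_0^tP_r^*Q\dif r=\cS h_t$. Hence
$$\cV'(\ell)=4\int_0^T\mE\Big[\<\nn_u\cS h_{T-t},\nn F\,\nn_vh_t-\nn_uO_\varphi\>-\vartheta\<\nn_uh_t,\nn_ub_\varphi\>\Big]\dif t .$$
By Corollary \ref{flux}, $|\cV'|\lesssim\la^{2-\delta}(\cV+T\|\varphi\|_2^2)$. Gronwall's inequality and \eqref{int} give
$$\cV(0)\lesssim\cV(\ell_1)+\ell_1^{\delta/2}T\|\varphi\|_2^2 .$$
For $\vartheta=0$, \eqref{F} gives $\cV(\ell_1)\lesssim T^2\ell_1^{-3/2}\|\varphi\|_{H^1}^2$. Taking $\ell_1=\ell_0\sqrt T$, and $\Pi_N\varphi$ in place of $\varphi$, we obtain \eqref{kry1}. For $\vartheta=1$, we have $\chi'=\chi$ at $\ell=\ell_1$. So Lemma \ref{wick} bounds $\cV(\ell_1)$, and \eqref{kry2} follows.
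\end{proof}

\subsection{Existence of weak solutions}

\begin{theorem}\label{exist}
The laws of $(u^N,v^N,A^N,W)$ are tight in $C(\mR_+;H^{-\eps}\times(H^{-2-\eps})^3)$. Every limit point is a weak solution of \eqref{kin} which satisfies \eqref{krylov} and for which $(u,v)$ is stationary.
\end{theorem}

\begin{proof}
Each $v^N_t$ is a white noise, so $\bE\|u^N_t-u^N_r\|_{H^{-2}}^p\lesssim|t-r|^p$ for all $p$. Interpolating with Lemma \ref{mom}, we get $\bE\|u^N_t-u^N_r\|_{H^{-\eps/2}}^p\lesssim|t-r|^{cp}$, where $c>0$ does not depend on $p$. Summing \eqref{kry1} over a Fourier basis gives $\bE\|A^N_t-A^N_r\|^2_{H^{-2-\eps/2}}\lesssim|t-r|^{1+c}$ for $|t-r|\leq1$. By Kolmogorov's criterion and compact embedding, $u^N$ and $A^N$ are tight. Then $v^N$ is tight by \eqref{trunc}.

Stationarity and \eqref{weak} pass to any limit point. So does the independence of the increments of $W$ from the past of $(u,v,A,W)$. By Fatou's lemma, \eqref{kry1} gives \eqref{krylov}. Finally, $\Theta[\Pi_N\e^{-2\ell_1\La}]\to\Theta[\e^{-2\ell_1\La}]$ uniformly in $x$ and on bounded subsets of $H^{-\eps}$. So \eqref{kry2} also passes to the limit. This proves \eqref{drift} for $t\leq1$, and then for all $t$ by stationarity.
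\end{proof}

\subsection{Uniqueness of the limit and the Markov property}

Consider a family of functions $h^\ell\in C_b^\infty(\mV^2)$, $0\leq\ell\leq\ell_1$, which may depend on $N$ and $\ell_1$. We call it \emph{tame} if, for every $k\geq0$, the norm $\|\sD^kh^\ell\|$ is bounded uniformly in $\ell,\ell_1,N$. A \emph{word} is a fixed finite product of operators of three kinds: $\cS$, multiplication by a cylinder function, and $P_t$ with $t\leq1$. By \eqref{energy}, the adjoint of a word is a word. By Leibniz' rule, \eqref{energy} and Theorem \ref{pde}, words preserve tameness.

\begin{lemma}\label{word}
If $\cW$ is a word, $h$ is tame and $\cM h=0$, then $|\mE_0\cW h-\mE_{\ell_1}\cW h|\lesssim\ell_1^{\delta/2}$. The constant depends on $\cW$ and on the bounds for $h$.
\end{lemma}

\begin{proof}
By Lemma \ref{flow}, $\frac\dif{\dif\ell}\mE\cW h=\mE[\cM,\cW]h$. This is a finite sum of terms $\mE\big[g\,[\cM,\mathcal T]g'\big]$, where $\mathcal T$ is a factor of $\cW$ and $g,g'$ are tame. We have $[\cM,\cS]=0$. For a cylinder function $f$,
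$$[\cM,f]g'=(\cO f)g'+2\nn_uf\cdot\nn_ug'+2\La\nn_vf\cdot\nn_vg' .$$
Only a fixed finite set of frequencies occurs here, so by \eqref{uv} the norm of this function is $O(\mu^{3/2})=O(\la^{3/4})$. Finally, by \eqref{div} and Duhamel's formula,
$$\mE\big[g\,[\cM,P_t]g'\big]=2\int_0^t\mE\<\nn_u\cS P_{t-r}\cS g,\nn F\,\nn_vP_rg'\>\dif r .$$
This is $O(\la^{2-\delta})$ by Corollary \ref{flux} and Theorem \ref{pde}. We conclude with \eqref{int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
\emph{Step 1: fixed $\ell_1>0$.} We restore the linear modes $|\xi|>N$ and regard the system with $\ell=\ell_1$ as an equation in $\cH:=H^{-2}\times H^{-3}$. By \eqref{F} and \eqref{Hess}, the map $F:H^{-2}\to L^2$ is bounded and Lipschitz, uniformly in $N$. Also $|V_{\ell_1}(\chi u)-V_{\ell_1}(0)|\leq C(\ell_1)\|u\|_{H^{-2}}$. By Proposition \ref{BK}, both $F(u)$ and $V_{\ell_1}(\chi u)-V_{\ell_1}(0)$ converge for every $u$ as $N\to\infty$, and the limits do not depend on $\Pi$.

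Hence $\rho_{\ell_1}$ converges in total variation. By Gronwall's inequality, the mild solutions converge pathwise, and they are Lipschitz in the initial value uniformly in $N$. In particular, for every word $\cW$, the number $\mE_{\ell_1}\cW1$ has a limit which does not depend on $\Pi$.

\emph{Step 2: convergence.} Let $f_1,\dots,f_n$ be cylinder functions and $t_1<\dots<t_n$. For large $N$, the expectation $\bE\prod_jf_j(u^N_{t_j},v^N_{t_j})$ equals $\mE_0\cW1$ for a word $\cW$. By Lemma \ref{word}, it differs from $\mE_{\ell_1}\cW1$ by $O(\ell_1^{\delta/2})$, uniformly in $N$. Let $N\to\infty$ and then $\ell_1\to0$. By Step 1, the expectation converges to a limit which does not depend on $\Pi$. Such expectations determine the law of a continuous process. Together with Theorem \ref{exist}, this proves the convergence, (i), (iii), the stationarity, and the existence of $\rho=\lim_N\rho^N$.

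\emph{Step 3: the Markov property.} Let $f$ be a cylinder function and $t\leq1$. Put
$$g:=P_{\ell_1,t}f,\qquad h^\ell:=\e^{(\ell_1-\ell)\cO}g .$$
Then $\cM h=0$. We have $\sD^k\e^{r\cO}g=(\e^{-r\La})^{\otimes k}\e^{r\cO}\sD^kg$. By Jensen's inequality, Lemma \ref{flow} and \eqref{mono}, the norm $\|\sD^kh^\ell\|$ is at most its value at $\ell=\ell_1$. So $h$ is tame by Theorem \ref{pde}, and $\mE_0(h^0)^2\leq\mE_{\ell_1}g^2$. Apply Lemma \ref{word} to $\mE[fP_t^*P_tf]$ and to $\mE[fP_t^*h]$. It shows that both $\mE_0(P_{0,t}f)^2$ and $\mE_0[h^0P_{0,t}f]$ equal $\mE_{\ell_1}g^2+O(\ell_1^{\delta/2})$. Therefore
\begin{align}\label{strong}
\int|P^N_tf-h^0|^2\dif\rho^N\lesssim\ell_1^{\delta/2}.
\end{align}
By Step 1, the functions $h^0$ are bounded and Lipschitz on $\cH$ uniformly in $N$. As $N\to\infty$, they converge pointwise to some $\bar h_{\ell_1}$. Let $\Phi$ be a bounded continuous functional of the path up to time $r$. The Markov property of \eqref{trunc} and \eqref{strong} give, in the limit,
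$$\big|\bE\big[\Phi\,\big(f(u_{r+t},v_{r+t})-\bar h_{\ell_1}(u_r,v_r)\big)\big]\big|\lesssim\ell_1^{\delta/4}\|\Phi\|_{L^2(\Omega)} .$$
So the conditional expectation of $f(u_{r+t},v_{r+t})$ given the path up to time $r$ is the $L^2$ limit of $\bar h_{\ell_1}(u_r,v_r)$ as $\ell_1\to0$. In particular it is a function of $(u_r,v_r)$. A monotone class argument extends this to bounded measurable $f$, and iteration extends it to all $t$. This proves (ii).
\end{proof}

\end{document}
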